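# Cycle-theoretic Connectivity for Varieties of Small Coindex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paranjape proved the weak Lefschetz conjecture for Chow groups, in any fixed codimension, for subvarieties of fixed multidegree in a projective space of large dimension. We replace projective space by any smooth polarised $n$-fold $(X,H)$ for which $K_X+(n+1-c)H$ is not big, with $c$ fixed. When $X$ is Fano of coindex $c$ we also compute the integral Chow groups of small dimension. The main step is to show that Fano manifolds of any fixed coindex and large dimension are weighted complete intersections.

## Introduction

An ample divisor in a smooth projective variety is expected to have the same rational Chow groups as the variety itself in small codimension [21, Conjecture 1.5]. K. H. Paranjape proved this for smooth subvarieties of fixed multidegree in $\mathbf P^n$, with $n$ large [21, Theorem 0.1]. His bound on $n$ was lowered by Esnault, Levine and Viehweg [6], Otwinowska [20], and Hirschowitz and Iyer [10]. Peters [22] treated weighted complete intersections, and Vial [23] treated varieties fibred by complete intersections. In these results the varieties come with equations. We show that a numerical condition on the canonical class is enough.

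**Theorem 0.1.** *Given integers $c\ge0$ and $d_1,\dots,d_r\ge1$, there is a constant $C$ with the following property. Let $X$ be a smooth complex projective variety of dimension $n$, and $H$ an ample line bundle such that $K_X+(n+1-c)H$ is not big. Let $Z\subset X$ be the zero scheme of any sections $f_i\in H^0(X,d_iH)$. If $n\ge(l+2)^C$, then*

1. *the map $\mathrm{CH}_l(Z)_{\mathbf Q}\to\mathrm{CH}_l(X)_{\mathbf Q}$ is an isomorphism;*
2. *if $Z$ is smooth, the map $\mathrm{CH}^l(X)_{\mathbf Q}\to\mathrm{CH}^l(Z)_{\mathbf Q}$ is an isomorphism.*

Paranjape's theorem is the case $X=\mathbf P^n$, $c=0$. In general the groups being compared may be infinite dimensional (see (1.3)).

Roitman's theorem on zero-cycles of complete intersections has an intrinsic form, due to Campana and to Kollár, Miyaoka and Mori: every Fano manifold has $\mathrm{CH}_0=\mathbf Z$ (see [17]). We obtain an intrinsic form of Paranjape's extension [21, Theorem 0.3] to cycles of higher dimension. We allow $r=0$, that is, $Z=X$.

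**Theorem 0.2.** *In the situation of (0.1), suppose that $-K_X=(n+1-c)H$. Then $C$ can be chosen so that:*

1. *if $n\ge C^{l+1}$, then $\mathrm{CH}_l(Z)\cong\mathbf Z$, generated by a subvariety $\mathbf P^l\subset Z$ of $H$-degree one;*
2. *if $n\ge(l+2)^C$, then $\mathrm{CH}_l(Z)_{\mathbf Q}\cong\mathbf Q$, and for smooth $Z$ also $\mathrm{CH}^l(Z)_{\mathbf Q}\cong\mathbf Q$.*

Manifolds with $-K_X=(n+1-c)H$ were classified by Kobayashi and Ochiai [15] for $c\le1$, by Fujita [8] for $c=2$, and by Mukai and Mella [19] for $c=3$. For very ample $H$, the methods of projective geometry apply (see [13]). For merely ample $H$ and general $c$, the first difficulty is to show that $H$ has a section at all. Both theorems above rest on the following result.

**Theorem 0.3.** *For every $c$ there is a constant $C$ with the following property. Let $X$ be a smooth complex projective variety of dimension $n\ge C$, with $H$ ample and $-K_X=(n+1-c)H$. Then*
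$$\bigoplus_{k\ge0}H^0(X,kH)\cong\mathbf C[x_1,\dots,x_s,y_1,\dots,y_t]/(g_1,\dots,g_\kappa),\qquad s+t-\kappa=n+1,$$
*where the $x_i$ have degree one and the $g_i$ are weighted homogeneous. The numbers $t$, $\kappa$, $\deg y_j$ and $\deg g_i$ are all at most $C$. In particular $X$ is a weighted complete intersection.*

Our constants are effective but large. For $X=\mathbf P^n$ they do not improve the known numerical ranges, and we do not reach the linear range of [21, Conjecture 1.9].

Section 1 reduces the geometry to the Fano case. In Section 2 we use lines to bound $h^0(kH)$ from above. In Section 3 we turn this into a lower bound for $h^0(H)$ and prove (0.3). Theorem 0.2 is proved in Section 4 and Theorem 0.1 in Section 5.

## 1. Preliminaries on the coindex

We work over $\mathbf C$. Throughout, $X$ is a smooth connected projective variety of dimension $n$ and $H$ is an ample line bundle on it.

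**Definition 1.1.** The pair $(X,H)$ is *Fano of coindex $c$* if $-K_X=(n+1-c)H$ with $c\le n$. A *line* (respectively *conic*) is a morphism $\mathbf P^1\to X$ of $H$-degree one (respectively two). An *$N$-plane* is a morphism $g:\mathbf P^N\to X$ with $g^*H\cong\mathcal O(1)$. It is finite and birational onto its image.

By [15] we have $c\ge0$, with equality only for $(\mathbf P^n,\mathcal O(1))$.

**Lemma 1.2.** *Suppose that $K_X+(n+1-c)H$ is not big and that $n\ge3c+3$. Then a general point of $X$ lies on a smooth subvariety $F$ of dimension at least $n-3c-3$ such that $(F,H|_F)$ is Fano of coindex at most $3c+3$.*

*Proof.* The class $K_X+(n-c)H$ is not pseudo-effective. By [5] it is negative on the members $\gamma$ of some covering family of irreducible curves. The class $A=K_X+(n+1)H$ is nef by the cone theorem, and
$$A\cdot\gamma<(c+1)H\cdot\gamma,\qquad -K_X\cdot\gamma>(n-c)H\cdot\gamma .$$
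By the theorem of Miyaoka and Mori [17, II.5.8], a very general point $x$ lies on a rational curve $L$ with
$$A\cdot L\le 2n\,\frac{A\cdot\gamma}{-K_X\cdot\gamma}\le3c+3 .$$

Among rational curves through $x$ with $A\cdot L\le 3c+3$, choose one of least $H$-degree. If $-K_X\cdot L>n+1$, bend and break gives a rational curve through $x$ of smaller $H$-degree. Its $A$-degree is no larger, since $A$ is nef, and this contradicts the choice of $L$. Hence $-K_X\cdot L\le n+1$, and
$$(n+1)H\cdot L=A\cdot L-K_X\cdot L\le2n+1 .$$
So $H\cdot L=1$, and $a=-K_X\cdot L$ is at least $n+1-(3c+3)$.

The deformations of $L$ form an unsplit covering family. Let $F$ be a general fibre of the associated almost holomorphic quotient [17, IV.4.16]. It is smooth, and $K_F=K_X|_F$. Every curve in $F$ is numerically proportional to $L$ on $X$ [17, IV.3.13.3], so $K_F+aH$ is numerically trivial. Thus $F$ is Fano, and therefore $K_F+aH$ is trivial. Finally $a-1\le\dim F\le n$. ∎

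**Remark 1.3.** The hypothesis of (0.1) holds whenever $X$ maps onto a variety of dimension $b$ with general fibre Fano of coindex at most $c-b$. The base and the degenerate fibres are arbitrary. For example, a projective bundle over a surface with $p_g>0$, with a tautological polarisation, satisfies it with $c=2$.

**Remark 1.4.** In (0.2) it would not suffice to assume that $X$ is Fano and that curves through a general point have anticanonical degree at least $n+1-c$. Let $n\ge4$, and blow up $\mathbf P^n$ along a smooth hypersurface $T$ of degree $n$ in a hyperplane. The result is Fano. Every curve not contained in the exceptional divisor or in the strict transform of the hyperplane has anticanonical degree at least $n$. But $\mathrm{CH}_1$ contains $\mathrm{CH}_0(T)$, which is infinite dimensional by the theorem of Mumford and Roitman. We do not know whether the same degree bound on *all* rational curves would suffice.

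## 2. Lines and the growth of sections

In this section $(X,H)$ is Fano of coindex $c\ge1$, with $n>2c$. Put $a=n+1-c$, so that $2a>n+2$. By Wiśniewski's theorem [24], $\operatorname{Pic}X\cong\mathbf Z$.

By Mori's theorem, every point lies on a rational curve of anticanonical degree at most $n+1$, and hence on a line. For $x\in X$ put
$$\mathcal C_x=\{f'(0): f\text{ a line with }f(0)=x\}\cup\{0\}\subset T_xX .$$
For general $x$, all lines through $x$ are free, so they form a family of pure dimension $a-2$. By Kebekus [14, Theorems 3.3 and 3.4], the tangent map from this family to $\mathbf P(T_xX)$ is a finite morphism. Thus $\mathcal C_x$ is a closed cone of pure codimension $c$.

Let $D\subset T_X$ be the saturated subsheaf whose general fibre is the span of $\mathcal C_x$. Fix a dense open set $X^0$ on which the statements above hold and on which $D$ is a subbundle with these fibres.

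**Lemma 2.1.** *If $g$ is a conic with $g(0)=x\in X^0$, then $g'(0)\in D_x$.*

*Proof.* This is clear for a double cover of a line, so let $g$ be birational onto its image. We may assume that $z=g(\infty)$ lies in $X^0\setminus\{x\}$.

Let $M$ be the stack of stable maps of genus zero and $H$-degree two, with marked points $p_1,p_2$, such that $p_1$ maps to $x$. Let $\mathbb L_1,\mathbb L_2$ be the cotangent line bundles. Take $\lambda\in T_x^*X$ vanishing on $D_x$. Applying $\lambda$ to the derivative at $p_1$ gives a section $\sigma$ of $\mathbb L_1$. We must show that $\sigma$ vanishes at $g$.

The locus in $M$ where $p_2$ maps to $z$ has dimension at least $2a-n-1>0$ at $g$. So there is a non-constant family $S\to T$ of such maps over a smooth complete curve, with $g$ as a member. The surface $S$ maps generically finitely to $X$, and the second marked section is contracted. By the Hodge index theorem that section has negative self-intersection, so
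$$\deg_T\mathbb L_2>0 .$$

Consider a fibre having a node that separates $p_1$ from $p_2$. By stability each side of the node has degree one. Each side is either a line carrying the marked point, or a line attached to a contracted component that carries the marked point and the node. So the separating node is unique, and the two lines pass through $x$ and $z$ respectively. Both lines are therefore free.

Hence $M$ is smooth at this point, and the node persists along a smooth divisor $\Delta$ whose local equation is the smoothing parameter. Along $\Delta$, the component carrying $p_1$ is a line or is contracted. So $\sigma$ vanishes on $\Delta$.

Let $\delta$ be the degree of the pull-back of $\Delta$ to $T$. The canonical section of $\mathbb L_1\otimes\mathbb L_2$ gives the standard identity
$$\deg_T\mathbb L_1+\deg_T\mathbb L_2=\delta .$$
If $\sigma|_T\ne0$, then $\deg_T\mathbb L_1\ge\delta$, which contradicts $\deg_T\mathbb L_2>0$. ∎

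**Proposition 2.2.** *For general $x$, the cone $\mathcal C_x$ spans $T_xX$.*

The proof goes through the integrability of $D$, as in the work of Hwang and Mok (see [12]). Lemma 2.1 replaces their smoothness assumption on $\mathbf P(\mathcal C_x)$.

*Proof.* Let $f_1,f_2$ be lines with $f_1(0)=f_2(0)=x\in X^0$. They are free, so their union can be smoothed with smooth total space. Near the node this gives a holomorphic map $G(u,v)$ to $X^0$, with $G(u,0)=f_1(u)$ and $G(0,v)=f_2(v)$ up to changes of parameter. The curves $uv=t\ne0$ map to conics.

Let $\theta$ be a local 1-form annihilating $D$. By (2.1), $G^*\theta$ annihilates $u\partial_u-v\partial_v$. Hence $G^*\theta=h\,d(uv)$ with $h$ holomorphic. So $G^*d\theta$ vanishes at the origin, that is,
$$d\theta\bigl(f_1'(0),f_2'(0)\bigr)=0 .$$
Such vectors span $D_x$, so $D$ is integrable.

Suppose that $T_X/D$ has rank $q>0$. A general line avoids the set of codimension at least two where $T_X/D$ is not locally free [17, II.3.7], and it is tangent to $D$. Bott's partial connection then gives a holomorphic connection on the pull-back of $\det(T_X/D)$ to the line, so this pull-back has degree zero. As $\operatorname{Pic}X\cong\mathbf Z$, the determinant is trivial. This gives a non-zero section of $\Omega_X^q$, which is impossible on a Fano manifold. ∎

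**Proposition 2.3.** *For all $k\ge0$,*
$$h^0(X,kH)\le(2c)!\binom{n+k}{n}.$$
*In particular $H^n\le(2c)!$. Moreover, the sections of $H$ vanishing to order at least two at a general point form a space of dimension at most $4^c$.*

Bounding sections by their order of vanishing along rational curves is a familiar method (see [17, Chapter V] and [12]). What we need is that the factor $(2c)!$ does not depend on $n$.

*Proof.* Take $x$ general, and write $T=T_xX$ and $\mathcal C=\mathcal C_x$. Let $E\subset\operatorname{Sym}T^*$ be the graded space of leading forms at $x$ of sections of $kH$. Then $\dim E=h^0(kH)$.

First, $E$ is closed under partial derivatives. This is Cartan's prolongation property (see [9]), and we recall the argument. The ranks of the jet maps are constant near $x$. So a section of order $j$ at $x$, with leading form $F$, extends to a holomorphic family of sections $s_y$ of order at least $j$ at $y$. The derivative of $s_y$ with respect to $y$, taken at $x$, is $-\partial F$ plus terms of order at least $j$.

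Next, a section of order $k+1$ at $x$ vanishes on every line through $x$. So the forms of degree $k+1$ in $E$ vanish on $\mathcal C$. Let $J\subset\operatorname{Sym}T$ be the ideal generated by the powers $v^{k+1}$ with $v\in\mathcal C$. The two facts together show that $J$, acting by differentiation, annihilates $E$. Hence
$$\dim E_j\le\dim(\operatorname{Sym}T/J)_j\quad\text{for all }j .$$

Put $e=2c$, and let $U\subset T$ be a general subspace of dimension $e$. We claim that $\mathcal C\cap U$ spans $U$. A reduced subscheme $W\subset\mathbf P^N$ of pure codimension $c$ is connected when $N\ge2c$, so $H^1(\mathcal I_W)=0$. If $W$ spans $\mathbf P^N$, it follows that a general hyperplane section of $W$ spans the hyperplane. The claim follows from (2.2) by repeating this step.

By Bertini's theorem we can therefore choose a basis $v_1,\dots,v_e$ of $U$ consisting of smooth points of $\mathcal C$ at which $\mathcal C\to T/U$ is a submersion. Complete it by $z_1,\dots,z_{n-e}$ to a basis of $T$. For each $i$, the cone $\mathcal C$ contains a germ
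$$v(\tau)=\sum_j\tau_jz_j+u(\tau),\qquad u(\tau)\in U,\quad u(0)=v_i .$$
All Taylor coefficients of $v(\tau)^{k+1}$ lie in $J$. For $|\alpha|\le k+1$, the coefficient of $\tau^\alpha$ is a non-zero multiple of $z^\alpha v_i^{\,k+1-|\alpha|}$ plus terms of lower degree in $z$. By induction on the degree in $z$, the ring $\operatorname{Sym}T/J$ is spanned by the monomials
$$z^\alpha v_1^{b_1}\cdots v_e^{b_e},\qquad|\alpha|\le k,\quad0\le b_i\le k-|\alpha| .$$
Their number is
$$\sum_{|\alpha|\le k}(k-|\alpha|+1)^e\le e!\sum_{|\alpha|\le k}\binom{k-|\alpha|+e}{e}=e!\binom{n+k}{n}.$$
For $k=1$, those of degree at least two have $\alpha=0$, so there are at most $2^e$ of them. ∎

## 3. Equations for Fano manifolds of small coindex

In this section we prove Theorem 0.3. We may assume $c\ge1$. A number is called *bounded* if it is bounded in terms of $c$ alone, and $n$ is assumed large compared with $c$. We keep the notation $a=n+1-c$.

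As in Fujita's work [8], we cut $X$ down by members of $|H|$. The use of multiplier ideals to control the singularities of such sections follows Ambro [1].

**Lemma 3.1.** *The rational map $\phi$ defined by $|H|$ has image of dimension at least $n-C_1$, with $C_1$ bounded.*

*Proof.* Let $P(k)=\chi(X,kH)$. By Kodaira vanishing, $P(k)=h^0(kH)$ for all integers $k>-a$. In particular $P$ vanishes at $-1,\dots,-(n-c)$, and $P(0)=1$. So
$$P(k)=\binom{k+n-c}{n-c}\,q(k/n),\qquad\deg q\le c,\quad q(0)=1 .$$
Applying (2.3) with $k=jn$ for $j=0,\dots,c$ gives
$$0\le q(j)\le(2c)!\prod_{i=0}^{c-1}\frac{jn+n-i}{n-i}\le(2c)!\,(2j+1)^c .$$
By Lagrange interpolation, the coefficients of $q$ are bounded. Hence
$$h^0(H)=(n-c+1)\,q(1/n)$$
differs from $n$ by a bounded amount. By the last assertion of (2.3), the differential of $\phi$ at a general point has rank at least $h^0(H)-4^c-1$. ∎

Let $B$ be the base locus of $|H|$. Choose a log resolution $\pi:X'\to X$ of the base ideal which is an isomorphism outside $B$. Write $\pi^*|H|=|M|+E$, with $|M|$ free.

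**Lemma 3.2.** *There is a bounded integer $\beta\ge0$ with $\dim B\le\beta$.*

*Proof.* Put $m_j=M^j\cdot(\pi^*H)^{n-j}$. If $Y_1,\dots,Y_j\in|H|$ are general, then $m_j$ is the $H$-degree of the closure of $(Y_1\cap\dots\cap Y_j)\setminus B$. So $m_j$ is a positive integer for $j\le n-C_1$, and $m_0\le(2c)!$.

Let $b$ be the codimension of $B$. We may assume $b\le n-C_1$. Then $Y_1\cap\dots\cap Y_b$ has pure codimension $b$ and contains a component of $B$ of that codimension. Hence $m_b<m_0$.

The Khovanskii–Teissier inequalities [18, §1.6] say that $m_j^2\ge m_{j-1}m_{j+1}$. So once the sequence has dropped, it decreases strictly for as long as it is positive. Thus
$$(2c)!>m_b>m_{b+1}>\dots>m_{n-C_1}\ge1,$$
and $n-b\le C_1+(2c)!$. ∎

Put $s=a-\beta-2$ and $m=n-s=\beta+c+1$. Let $x_1,\dots,x_s$ be general sections of $H$, and let $Y$ be their zero scheme.

**Lemma 3.3.** *The scheme $Y$ is a normal variety of dimension $m$ with canonical singularities, and $-K_Y=(\beta+2)H|_Y$.*

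*Proof.* Let $\mathcal J=\pi_*\mathcal O(K_{X'/X}-sE)$ be the multiplier ideal of $s\cdot|H|$, and let $N$ be its zero scheme. It is supported on $B$. Nadel vanishing [18, §9.4] gives $H^i(\mathcal J(kH))=0$ for $i>0$ and $k+a>s$.

For $k=-1,\dots,-(\beta+1)$, both $\mathcal J(kH)$ and $\mathcal O_X(kH)$ therefore have no cohomology at all. So the polynomial $\chi(\mathcal O_N(kH))$, of degree at most $\beta$, has $\beta+1$ zeros. Hence $N$ is empty, that is, $K_{X'/X}-sE$ is effective.

Outside $B$, the scheme $Y$ is smooth of dimension $m$, and $\dim B\le m-2$. So $Y$ is a complete intersection of ample divisors which is regular in codimension one. It is therefore connected and normal.

The intersection $Y'$ of the corresponding members of $|M|$ is a resolution of $Y$. By adjunction,
$$K_{Y'/Y}=(K_{X'/X}-sE)|_{Y'},$$
which is effective. Adjunction also gives the formula for $K_Y$. ∎

*Proof of Theorem 0.3.* Let $R=\bigoplus_kH^0(X,kH)$. Kodaira vanishing gives $H^i(X,kH)=0$ for $0<i<n$ and all $k$. So $R$ is Cohen–Macaulay, and the Koszul complex shows that $R_k\to H^0(Y,kH)$ is surjective.

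We use Kollár's effective base point free theorem [16]: if $Y$ is projective and klt of dimension $m$, $L$ is a nef Cartier divisor, and $L-K_Y$ is nef and big, then $|wL|$ is free for some $w$ depending only on $m$. By (3.3) this applies to $H|_Y$, with $w$ bounded.

Choose $m+1$ elements of $R_w$ with no common zero on $Y$. Together with $x_1,\dots,x_s$ they form a homogeneous system of parameters. So $R$ is a free module over the polynomial ring they generate, of rank $w^{m+1}H^n$, which is bounded.

Since $\dim R_k=P(k)$ for $k>-a$, the Hilbert series of $R$ has degree at most $-a$ as a rational function. The elements of a homogeneous basis therefore have degree at most
$$s+(m+1)w-a\le(m+1)w .$$

Take as generators of $R$ the parameters and the basis elements of positive degree. Take as relations the multiplication table of the basis. This gives
$$R=\mathbf C[x_1,\dots,x_s,y_1,\dots,y_t]/I,$$
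where $t$ and the $\deg y_j$ are bounded, and $I$ has a bounded number of homogeneous generators of bounded degree.

It remains to show that $I$ is a complete intersection. The argument is a version of Faltings' criterion [7]. The punctured cone $X^*=\operatorname{Spec}R\setminus\{0\}$ is a $\mathbf G_m$-bundle over $X$. So it is smooth, of codimension $\kappa=s+t-n-1$ in $\mathbf A^{s+t}$. From the generators of $I$, choose a minimal subset $g_1,\dots,g_\mu$ whose differentials have rank $\kappa$ everywhere on $X^*$. The linear relations among these differentials form a subbundle $Q\subset\mathcal O_{X^*}^\mu$ of rank $\mu-\kappa$.

Let $W_i\subset X^*$ be the locus where the $i$-th coordinate vanishes on $Q$. By minimality it is non-empty. It is $\mathbf G_m$-invariant, and it has codimension at most $\mu$ in $\mathbf A^{s+t}$. The closures of the $W_i$ all contain the origin. Since $s+t>\mu^2$, they also have a common point in $X^*$. At that point $Q=0$, so $\mu=\kappa$.

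Let $V$ be the scheme defined by $g_1,\dots,g_\kappa$. It is smooth of dimension $n+1$ along $X^*$, so $X^*$ is open and closed in $V\setminus\{0\}$. But $V\setminus\{0\}$ is connected. Indeed, substituting $y_j=u_j^{\deg y_j}$ shows that it is the image of the punctured cone over an intersection of $\kappa\le s+t-2$ hypersurfaces in $\mathbf P^{s+t-1}$. Hence $V\setminus\{0\}=X^*$. So $V$ is a generically reduced complete intersection, hence reduced, and $I=(g_1,\dots,g_\kappa)$. ∎

## 4. Cycles of small dimension

From now on, constants may also depend on $d_1,\dots,d_r$. We begin with an affine form of the induction on the degree in [21, §4.2].

**Fact 4.1.** Let $K$ be a function field of transcendence degree at most $l$ over $\mathbf C$. Any $\rho$ forms over $K$ of positive degrees at most $d$, in at least $N+\rho d^lN^d$ variables, vanish on a linear subspace of dimension $N$. Over an algebraically closed field the factor $d^l$ can be omitted.

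Indeed, to enlarge such a subspace of dimension less than $N$, one solves at most $\rho N^d$ homogeneous equations of degree at most $d$ on a complement. This is possible by the theorem of Tsen and Lang.

**Fact 4.2.** Let $V\to W$ be a morphism of schemes of finite type over a field. Suppose that $\mathrm{CH}_{j-e}(V_\eta)=0$ for every point $\eta\in W$ whose closure has dimension $e\le j$. Then $\mathrm{CH}_j(V)=0$. The same holds with rational coefficients.

Indeed, a subvariety dominating the closure of $\eta$ is then equivalent to a cycle lying over a smaller closed set, and one argues by induction on $e$.

**Lemma 4.3.** *Given $\rho$ and $d$, there is a constant $C$ with the following property. Let $V\subset\mathbf A^N_K$ be defined by $\rho$ polynomials of degree at most $d$.*

1. *If $N\ge C^{l+1}$ and $K$ is a function field over $\mathbf C$, then $\mathrm{CH}_j(V)=0$ whenever $j+\operatorname{trdeg}K\le l$.*
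2. *If $N\ge(l+2)^C$ and $K$ is any field, then $\mathrm{CH}_j(V)_{\mathbf Q}=0$ for $j\le l$.*

*Proof.* We use induction on $d$. For $d=0$, the scheme $V$ is empty or equal to $\mathbf A^N_K$, and $N>l$ suffices.

For $d>0$, let $N'$ be the bound for degree $d-1$. By (4.1), the homogeneous parts of degree $d$ vanish on a subspace of dimension $N'$. The fibres of the projection of $V$ along this subspace are defined in $\mathbf A^{N'}$ by $\rho$ polynomials of degree at most $d-1$. Now (4.2) gives (1). For (2), first replace $K$ by its algebraic closure, which is injective on rational Chow groups. ∎

*Proof of Theorem 0.2.* By (0.3), $Z$ is defined in the variables $(x,y)$ by a bounded number of weighted homogeneous polynomials of bounded positive degree. Expand each of them as $\sum_\gamma h_\gamma(x)y^\gamma$. This gives a bounded number of forms $h_\gamma$.

Let $N>l$ be the bound from the relevant part of (4.3). By (4.1), all the $h_\gamma$ of positive degree vanish on a subspace $\Lambda\subset\mathbf C^s$ of dimension $N$. Choose coordinates $x=(x',x'')$ with $\Lambda=\{x'=0\}$. Put
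$$Z_0=Z\cap\{x'=0\},\qquad\Pi=\{x'=y=0\}\cong\mathbf P^{N-1}.$$

On $\{x'=0\}$ the equations of $Z$ involve only $y$. So $\Pi\subset Z_0$, and $Z_0\setminus\Pi$ is a vector bundle of rank $N$ over $Z\cap\{x=0\}$. Here we use that $X^*\to X$ is a $\mathbf G_m$-bundle. Hence $\mathrm{CH}_l(Z_0\setminus\Pi)=0$.

The coordinates $x'$ define a morphism $Z\setminus Z_0\to\mathbf P^{s-N-1}$. Its fibres are affine schemes in the variables $(x'',y)$, defined by a bounded number of equations of bounded degree. By (4.2) and (4.3), $\mathrm{CH}_l(Z\setminus Z_0)$ vanishes, integrally in case (1) and rationally in case (2).

With the same coefficients, $\mathrm{CH}_l(\Pi)\to\mathrm{CH}_l(Z)$ is therefore surjective. It is injective because the $H$-degree is defined on $\mathrm{CH}_l(Z)$.

Now let $Z$ be smooth. We have shown that $\mathrm{CH}_j(Z)_{\mathbf Q}=\mathbf Q[\mathbf P^j]$ for all $j\le l$. The decomposition of the diagonal [21, Proposition 5.1] gives, with rational coefficients,
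$$\Delta_Z=\sum_{j\le l}\gamma_j\times[\mathbf P^j]+\Theta .$$
Here $\gamma_j\in\mathrm{CH}^j(Z)_{\mathbf Q}$, and $\Theta$ is supported on $W\times Z$ with $\operatorname{codim}W>l$. Applying this to $\alpha\in\mathrm{CH}^l(Z)_{\mathbf Q}$ gives $\alpha=\deg(\alpha|_{\mathbf P^l})\,\gamma_l$. Since $H^l\ne0$, the group has rank one. ∎

## 5. Affine spaces and the diagonal

We now prove Theorem 0.1. We have no equations for the degenerations of the subvarieties $F$ of (1.2). We avoid them by covering the complement of a divisor with a proper family of affine spaces. These affine spaces play the role of the "strong planes" of Roitman, of [6] and of [10].

**Proposition 5.1.** *Given $c$ and $d$, there is a constant $C$ with the following property. Suppose that $K_X+(n+1-c)H$ is not big, and that $n\ge(N+1)^C$ with $N\ge1$. Let $U$ be the complement of a divisor $\{f=0\}\in|dH|$. Then there is a projective surjective morphism $p:V\to U$, where $V$ is a Zariski locally trivial $\mathbf A^N$-bundle over a smooth quasi-projective variety.*

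*Proof.* A general point of $U$ lies on a subvariety $F$ as in (1.2). Apply (0.3) to $F$, and lift $f|_F$ to a polynomial in $(x,y)$. Represent the point by $(x_0,y_0)$.

For each $h\in\{g_1,\dots,g_\kappa,f\}$, consider the homogeneous parts of positive degree of $\xi\mapsto h(x_0+\xi,y_0)$. By (4.1), they all vanish on a subspace $\Lambda\subset\mathbf C^s$ of dimension $N$, which we may choose with $\Lambda\cap\mathbf Cx_0=0$. Consider the map
$$(u,\xi)\longmapsto\bigl(ux_0+\xi,\ (u^{\deg y_j}y_{0j})_j\bigr),\qquad u\in\mathbf C,\ \xi\in\Lambda .$$
It is $\mathbf G_m$-equivariant, it lands in the cone over $F$, and it sends only the origin to the vertex. So it defines an $N$-plane through the given point, on which $f$ restricts to $u^df(x_0,y_0)$.

Since $\mathbf C$ is uncountable, some irreducible family of $N$-planes, on which $f$ restricts to a $d$-th power of a linear form, dominates $X$. Choose a smooth projective model $S$ of its base on which the map to the Chow variety of $X$ is a morphism. Let $\mathcal P\to S$ be the normalisation of the universal cycle. It is equidimensional, the pull-back of $H$ is relatively ample, and the general fibre is $(\mathbf P^N,\mathcal O(1))$. A projective morphism of normal varieties with these properties is a projective bundle, with the given line bundle as $\mathcal O(1)$ ([2, Proposition 4.10]; see also [11]).

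Being a $d$-th power of a linear form is a closed condition, so $f$ restricts to such a power, possibly zero, on every fibre of $\mathcal P$. Let $S'\subset S$ be the open set where this restriction is non-zero. The inverse image $V\subset\mathcal P$ of $U$ is the complement of a hyperplane subbundle in $\mathcal P|_{S'}$. Since $\mathcal P\to X$ is projective and surjective, so is $V\to U$. ∎

From here on all coefficients are rational. We use Bloch's higher Chow groups $\mathrm{CH}_j(-,i)$, which are built from cycles of dimension $j+i$. We need their localisation sequence, homotopy invariance and projection formula [3].

Let $T$ be a smooth projective variety and $m\ge1$. For a quasi-projective scheme $Y$ put
$$A^m(T,Y,i)=\varinjlim_W\mathrm{CH}_{\dim T}\bigl((T\setminus W)\times Y,\,i\bigr),$$
where $W$ runs over the closed subsets of $T$ of codimension at least $m$.

**Lemma 5.2.** *In the situation of (0.1), with $C$ large enough, the inclusion $\iota:Z\to X$ induces isomorphisms*
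$$\mathrm{CH}_l(Z)\cong\mathrm{CH}_l(X),\qquad A^m(T,Z,0)\cong A^m(T,X,0)$$
*for all $T$ and all $m\le l+r+1$.*

*Proof.* We may assume that $r\ge1$ and that all the $f_i$ are non-zero. Put $N=l+2r+1$. Let $G(-,i)$ denote either $\mathrm{CH}_l(-,i)$ or $A^m(T,-,i)$.

Let $U$ be an intersection of one or more of the sets $\{f_i\ne0\}$. Apply (5.1) to the product of the corresponding $f_i$. We get $p:V\to U$, with $V$ an $\mathbf A^N$-bundle over $S'$. Let $\eta$ be a $p$-ample class and $e$ the relative dimension of $p$.

For any open $T^0\subset T$ and any class $\alpha$ on $T^0\times U$, the class $p_*(\eta^e\cdot p^*\alpha)$ is a fixed positive multiple of $\alpha$. So we have surjections
$$\mathrm{CH}_{j-N}(T^0\times S',i)\cong\mathrm{CH}_j(T^0\times V,i)\twoheadrightarrow\mathrm{CH}_j(T^0\times U,i),$$
compatible with shrinking $T^0$.

Let $i\le r$. If $T$ is a point and $j=l$, the group on the left is zero. If $j=\dim T$, a cycle on the left projects to a subset of $T$ of codimension at least $N-i\ge m$, so it dies in the limit. In both cases $G(U,i)=0$.

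The set $X\setminus Z$ is the union of the $r$ sets $\{f_i\ne0\}$. Applying the Mayer–Vietoris sequence $r-1$ times gives $G(X\setminus Z,i)=0$ for $i\le1$. The localisation sequence gives the result. ∎

*Proof of Theorem 0.1.* Part (1) is contained in (5.2). For (2) we argue as Bloch and Srinivas do [4]. Let $Z$ be smooth. It is connected, by (1) for zero-cycles, and it has codimension at most $r$.

A class in $\mathrm{CH}_{\dim T}(T\times Y)$, with $Y$ smooth and projective, acts as a map $\mathrm{CH}^l(Y)\to\mathrm{CH}^l(T)$. This map is zero if the class is supported on $W\times Y$ with $\operatorname{codim}W>l$.

Apply (5.2) with $T=X$ and $m=l+r+1$. Surjectivity gives
$$\Delta_X=(1\times\iota)_*\Gamma+\Theta,\tag{5.3}$$
where $\Gamma\in\mathrm{CH}_n(X\times Z)$, and $\Theta$ is supported on $W\times X$ with $\operatorname{codim}W\ge l+r+1$. Hence $\Gamma^*\iota^*$ is the identity on $\mathrm{CH}^l(X)$.

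Now restrict (5.3) to $Z\times X$, and put $\Gamma_Z=(\iota\times1)^*\Gamma$. We find that $(1\times\iota)_*(\Delta_Z-\Gamma_Z)$ is supported on $(W\cap Z)\times X$. The set $W\cap Z$ has codimension at least $l+1$ in $Z$.

Apply (5.2) with $T=Z$ and $m=l+1$. By injectivity, $\Delta_Z-\Gamma_Z$ is supported on $W'\times Z$ with $\operatorname{codim}W'>l$. Hence $\iota^*\Gamma^*=\Gamma_Z^*$ is the identity on $\mathrm{CH}^l(Z)$, and $\iota^*$ is an isomorphism. ∎
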